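# Universal Steiner Trees Beyond the Logarithmic Barrier: Oblivious Buy-at-Bulk Has Exponent 3/2 in Euclidean Space

Claude

*Autonomous unpublished manuscript*

## Abstract

Goel and Post showed that, for known demands, one tree approximates single-sink buy-at-bulk within a constant factor for every concave cost function. If the demands are also unknown, the problem contains universal Steiner tree. The best known bounds for $n$-point metrics have been $\Omega(\log n)$ and $O(\log^2 n)$ since 2006.

We prove a superlogarithmic lower bound, $\Omega(\log^{3/2}n/(\log\log n)^{9/2})$. It holds for arbitrary fixed routes, for the single cost function $\min(x,1)$, and in Euclidean space. We also prove that every $n$-point Euclidean metric has one spanning tree that is $O(\log^{3/2}n)$-competitive for all demands and all concave costs simultaneously. The optimal Euclidean ratio is therefore $(\log n)^{3/2-o(1)}$, and the $O(\log n)$ guarantee of random tree embeddings cannot be derandomized.

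## 1. Introduction

Let $X$ be an $n$-point metric space, viewed as a complete graph, with a root $o$. A *routing* $\mathcal P$ fixes a path $P_v$ from each $v\in X$ to $o$. In particular, a spanning tree defines a routing. Given demands $q_v\ge0$ and a concave nondecreasing $f$ with $f(0)=0$, the cost of $\mathcal P$ is
$$\sum_e \operatorname{len}(e)\,f\Big(\sum_{v:\,e\in P_v}q_v\Big).$$
The *universal ratio* of $\mathcal P$ is the supremum, over all $q$ and $f$, of this cost divided by the cost of the best routing for $(q,f)$.

The special case $f(x)=\min(x,1)$, $q=\mathbf 1_S$ gives the *Steiner ratio*
$$\alpha(\mathcal P)=\max_{\emptyset\ne S\subseteq X\setminus\{o\}}\frac{c_{\mathcal P}(S)}{\mathrm{OPT}(S)}.$$
Here $c_{\mathcal P}(S)$ is the total length of the edges in $\bigcup_{v\in S}P_v$, and $\mathrm{OPT}(S)$ is the length of a minimum Steiner tree for $S\cup\{o\}$. Minimizing $\alpha$ over trees is the *universal Steiner tree* problem. Minimizing it over all routings is the *oblivious Steiner tree* problem.

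### Previous results

**Known demands.** Improving on Goel and Estrin [8], Goel and Post [9] found a distribution over trees with constant expected ratio for every $f$. They then settled their main open question by finding a single such tree [10].

**Unknown demands, randomized routing.** Random tree embeddings give expected ratio $O(\log n)$ for each fixed $(q,f)$ [1, 6]. This is optimal; see [3].

**Unknown demands, fixed routing.**

- Jia, Lin, Noubir, Rajaraman and Sundaram [13] introduced universal Steiner trees and gave the lower bound $\Omega(\log n)$.
- Gupta, Hajiaghayi and Räcke [11] gave the upper bound $O(\log^2 n)$ for universal Steiner trees in metrics and for oblivious network design.
- Filtser [7] obtained $\tilde O(d^3)\cdot\log n$ in doubling dimension $d$, and hence in $\mathbb R^d$.
- Busch et al. [4] obtained $O(\log^7n)$ when the tree must be a subgraph of a given graph. Their paper tabulates these bounds.

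To my knowledge, no lower bound above $\Omega(\log n)$ was known for any of these versions. Nor was an upper bound below $O(\log^2n)$ known for Euclidean metrics of unrestricted dimension.

### New results

**Theorem 1 (lower bound).** For every sufficiently large $n$ there is a rooted $n$-point Euclidean metric on which every routing has Steiner ratio
$$\Omega\left(\frac{\log^{3/2}n}{(\log\log n)^{9/2}}\right).$$

**Theorem 2 (upper bound).** Every rooted $n$-point subset of $\mathbb R^d$ has a spanning tree with universal ratio
$$O\left(\sqrt{\min(d,\log n)}\cdot\log n\right).$$

Theorem 1 applies to universal Steiner trees in metrics and in graphs. It also applies to deterministic single-path oblivious network design, with one sink or many.

It also separates the two objectives of [9], namely the maximum of the expected ratio and the expectation of the maximum ratio. With known demands, both can be made $O(1)$. With unknown demands, the first can be made $O(\log n)$, while the second can be forced to be $(\log n)^{3/2-o(1)}$.

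The two theorems determine the Euclidean ratio up to a power of $\log\log n$. They do not close the gap for general metrics, where the exponent now lies between $3/2$ and $2$.

### Methods and credit

The lower bound is a volume argument. From a good routing we construct a Lipschitz map of a $d$-dimensional ball that moves points by at most half the radius, yet has a very small Jacobian. This contradicts Brouwer's theorem. The exponent $3/2$ arises because connected sets of bounded length are thin in high dimension, a phenomenon familiar from isoperimetric inequalities for convex hulls of curves [16]. Comparing the Jacobian of a barycenter map with its degree is in the spirit of Besson, Courtois and Gallot [2].

The upper bound uses the random ball carving of Charikar, Chekuri, Goel, Guha and Plotkin [5], with fresh randomness in every cluster. The new ingredient is an analysis that controls all $2^n$ terminal sets through a union bound over only $n^2$ segments.

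We use the following standard facts.

- **Kirszbraun's theorem.** A Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same Lipschitz constant.
- **Rademacher's theorem and the area formula.** Lipschitz maps between finite-dimensional spaces are differentiable almost everywhere. If $B\subset\mathbb R^d$ is a ball and $F:B\to\mathbb R^d$ is Lipschitz, then $\operatorname{vol}F(B)\le\int_B|\det DF|$.
- **The Johnson–Lindenstrauss lemma** [14]. Every $n$-point Euclidean metric embeds in $\mathbb R^{O(\log n)}$ with distortion at most $2$.
- **Mecke's formula** [15, Chapter 4]. For a Poisson process $N$ with nonatomic intensity $\mu$ and a measurable $g\ge0$,
$$\mathbb E\sum_{\mathcal B\subset N,\ |\mathcal B|=k}g(\mathcal B,N\setminus\mathcal B)=\frac1{k!}\int\mathbb E\,g(\{b_1,\dots,b_k\},N)\,d\mu^k .$$

All implicit constants are absolute.

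## 2. The Steiner cost is the hardest concave cost

The next lemma combines the atomic functions of [8] with the sampling idea of Gupta, Kumar and Roughgarden [12].

**Lemma 3.** The universal ratio of $\mathcal P$ is at most $\frac{e}{e-1}\alpha(\mathcal P)$.

*Proof.* Fix demands $q$ and a competing routing $\mathcal P^*$. On the finitely many loads that occur, $f$ agrees with a nonnegative combination of functions $\min(x,M)$. It therefore suffices to treat one such function.

Put each $v$ in $S$ independently with probability $1-e^{-q_v/M}$. In either routing, an edge with load $x$ is used by $S$ with probability $1-e^{-x/M}$, and
$$(1-1/e)\min(x,M)\le M(1-e^{-x/M})\le\min(x,M).$$
Take expectations in $c_{\mathcal P}(S)\le\alpha(\mathcal P)\,c_{\mathcal P^*}(S)$ and multiply by $M$. ∎

## 3. The lower bound

In this section, $B(x,r)$ is the closed Euclidean ball and $\operatorname{len}$ is one-dimensional Hausdorff measure. We write $\operatorname{mst}$ for minimum spanning tree length.

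Let $d$ be large and put $B=B(0,4)\subset\mathbb R^d$. Let $V$ be a maximal $d^{-2}$-separated subset of $B$, and choose a root $o$ with $|o|=6$. Comparing volumes gives $|V|+1\le(9d^2)^d$.

**Theorem 4.** For each $v\in V$, let $P_v$ be any polygonal path in $\mathbb R^d$ from $v$ to $o$. Suppose that
$$\operatorname{len}\Big(\bigcup_{v\in S}P_v\Big)\le\alpha\cdot\operatorname{mst}(S\cup\{o\})\qquad\text{for all }S\subseteq V.$$
Then $\alpha=\Omega(d^{3/2}/\log^3d)$.

*Deduction of Theorem 1.* Take the largest $d$ with $(9d^2)^d\le n$, so that $d=\Theta(\log n/\log\log n)$. Add arbitrary points of $\mathbb R^d$ to $V\cup\{o\}$ until there are $n$. Draw the edges of a routing $\mathcal P$ as straight segments. Since $\mathrm{OPT}(S)\le\operatorname{mst}(S\cup\{o\})$, the hypothesis of Theorem 4 holds with $\alpha=\alpha(\mathcal P)$. ∎

To prove Theorem 4, put
$$\Lambda=50\alpha,\qquad J=\lceil2\log_2d\rceil .$$
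Suppose for contradiction that
$$\Lambda\le c_0\,d^{3/2}/J^3, \tag{1}$$
where $c_0\le1$ is a small absolute constant chosen below.

### 3.1 Mixtures of routes are thin

Let $A_v$ be the initial part of $P_v$, stopped when it first reaches distance $1$ from $v$. Put
$$A(S)=\bigcup_{v\in S}A_v,\qquad \Sigma=A(V)\subset B(0,5).$$
For $x\in B$, let $\ell_x(S)$ be the infimum of the lengths of connected polygonal sets containing $S\cup\{x\}$, with $\ell_x(\emptyset)=0$. Then
$$|\ell_x(S)-\ell_y(S)|\le|x-y|,\qquad \ell_x(S\cup S')\le\ell_x(S)+\ell_x(S').$$
A minimum spanning tree is at most twice as long as any Steiner tree, and $|x-o|\le10$. Hence
$$\operatorname{len}A(S)\le2\alpha(\ell_x(S)+10). \tag{2}$$

Integrals and norms of functions on $\Sigma$ are taken with respect to length. Let $H\subset L^2(\Sigma)$ consist of the functions whose value at $z$ depends only on $\{v:z\in A_v\}$. This space is finite-dimensional and closed under pointwise operations. A *mixture* is a function $\psi=\mathbb E\,\mathbf 1_{A(S)}\in H$, where $S$ is a random subset of $V$.

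**Lemma 5.** Let $\psi\ne0$ be a mixture, $\theta>0$, and $k\ge1$ an integer. There is a linear subspace $W\subseteq\mathbb R^d$ of dimension at most $k$ such that
$$\psi(z)>\theta\quad\Longrightarrow\quad\operatorname{dist}(z,W)\le\frac{10\|\psi\|_1}{\theta k}.$$

*Proof.* Let $s=\|\psi\|_1/(\theta k)$. If $s>1/2$, take $W=\{0\}$.

Suppose $s\le1/2$. If $z\in A_v$, then one endpoint of $A_v$ is at distance at least $1/2$ from $z$. So $A_v$ has length at least $s$ inside $B(z,s)$. Consequently, whenever $\psi(z)>\theta$,
$$\int_{B(z,s)}\psi\ \ge\ s\,\psi(z)\ >\ \|\psi\|_1/k .$$
A maximal family of such points with pairwise distances greater than $2s$ therefore has at most $k$ members. Let $W$ be their span. ∎

This lemma is where determinism enters. For a randomized routing, the routes to be approximated would vary with the random seed.

### 3.2 A stable choice of mixture near each point

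Put $\Psi(\varphi)=\int(\varphi-\varphi^2/2)$. For a distribution $p$ on subsets of $V$, write $\varphi_p=\mathbb E_p\mathbf 1_{A(S)}$. For $x\in B$ and a price $\lambda\in[\Lambda,2\Lambda]$, define
$$U_\lambda(x)=\max_p\ \big\{\Psi(\varphi_p)-\lambda\,\mathbb E_p\ell_x(S)\big\}.$$
One may picture an adversary who is rewarded for activating routes and pays for the tree that reaches their sources. Fix a maximizer and call its mixture $\varphi_{\lambda,x}$. Set $\lambda_i=\Lambda(1+i/J)$ for $0\le i\le J$.

**Lemma 6.** For $x,y\in B$ and $\lambda\in[\Lambda,2\Lambda]$, the following hold.

1. $|U_\lambda(x)-U_\lambda(y)|\le\lambda|x-y|$ and $\|\varphi_{\lambda,x}-\varphi_{\lambda,y}\|_2^2\le2\lambda|x-y|$.
2. $\varphi_{\lambda,x}$ vanishes outside $B(x,3/2)$, and $1/4\le U_\lambda(x)\le\Lambda$.
3. $U_\lambda(x)/2\le\|\varphi_{\lambda,x}\|_2^2\le2U_\lambda(x)$.
4. For some $i\in\{1,\dots,J\}$, depending on $x$, we have $\|\varphi_{\lambda_i,x}\|_1\le4J\,U_{\lambda_i}(x)$.

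*Proof.* Let $p$ be the chosen maximizer at $(\lambda,x)$. Abbreviate $\varphi=\varphi_p$, $U=U_\lambda(x)$ and $m=\lambda\mathbb E_p\ell_x(S)$, so that $U=\Psi(\varphi)-m$.

For any distribution $p'$, the objective at $(1-t)p+tp'$ is a quadratic polynomial in $t$. Its linear coefficient is nonpositive by optimality. Its quadratic coefficient is $-\frac12\|\varphi_{p'}-\varphi\|_2^2$. Thus
$$\Psi(\varphi_{p'})-\lambda\mathbb E_{p'}\ell_x(S)\le U-\tfrac12\|\varphi_{p'}-\varphi\|_2^2. \tag{3}$$

*Part 1.* Apply (3) to the maximizer at $y$. This gives
$$U_\lambda(y)-\lambda|x-y|\le U_\lambda(x)-\tfrac12\|\varphi_{\lambda,x}-\varphi_{\lambda,y}\|_2^2 .$$
Both claims follow from this inequality and the one with $x$ and $y$ exchanged.

*Part 2.* Suppose $p(S)>0$, and move this probability to the empty set. Then $\Psi$ decreases by at most $p(S)\operatorname{len}A(S)$, and the penalty decreases by $\lambda p(S)\ell_x(S)$. Optimality and (2) give
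$$50\alpha\,\ell_x(S)\le\operatorname{len}A(S)\le2\alpha(\ell_x(S)+10).$$
So $\ell_x(S)<1/2$. It follows that $A(S)\subset B(x,3/2)$ and $\operatorname{len}A(S)\le21\alpha$. In particular, $U\le\Lambda$.

For the lower bound, use a single $v\in V$ with $|v-x|\le d^{-2}$. This gives $U\ge\frac12-2\Lambda d^{-2}\ge\frac14$ by (1).

*Part 3.* Taking $p'$ concentrated on $\emptyset$ in (3) gives $\|\varphi\|_2^2\le2U$.

For the other bound, consider the union of two independent samples from $p$. Its mixture is $2\varphi-\varphi^2$ and its penalty is at most $2m$. Therefore
$$U\ge\Psi(2\varphi-\varphi^2)-2\Psi(\varphi)+2U.$$
Rearranging,
$$U\le2\Psi(\varphi)-\Psi(2\varphi-\varphi^2)=\tfrac12\int(2\varphi-\varphi^2)^2\le2\|\varphi\|_2^2 .$$

*Part 4.* Some $i\in\{1,\dots,J\}$ satisfies $U_{\lambda_{i-1}}(x)\le2U_{\lambda_i}(x)$. Otherwise $U_{\lambda_0}(x)>2^J/4\ge d^2/4\ge\Lambda$, contradicting part 2.

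Take $\lambda=\lambda_i$ and evaluate its maximizer at the price $\lambda_{i-1}$. We get $U+(\Lambda/J)\mathbb E_p\ell_x(S)\le2U$, so $m\le2JU$. Finally,
$$\|\varphi\|_1=U+m+\tfrac12\|\varphi\|_2^2\le(2+2J)U\le4JU.\qquad∎$$

### 3.3 Local barycenter maps

Assign each $x\in B$ a *type* $a=(i,K)$. Here $i$ is an index given by Lemma 6(4), and $K$ is the integer power of two with $K\le U_{\lambda_i}(x)<2K$. Thus $1/4\le K\le\Lambda$, and there are finitely many types.

Fix a type $a=(i,K)$ that occurs, and let $Y_a$ be the set of points of that type. For $y\in Y_a$, write $\varphi_y=\varphi_{\lambda_i,y}$. Then
$$\|\varphi_y\|_2^2\ge K/2,\qquad\|\varphi_y\|_1\le8JK. \tag{4}$$

Set
$$\eta=\frac1{64},\qquad\theta=\frac1{64J},\qquad r_a=\frac{\eta^2K}{4\Lambda},\qquad L_a=\frac{\eta\sqrt K}{r_a}=\frac{256\Lambda}{\sqrt K}.$$
Let $N_a$ be a maximal $r_a$-separated subset of $Y_a$. For distinct $y,y'\in N_a$, Lemma 6(1) gives
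$$\|\varphi_y-\varphi_{y'}\|_2\le\eta\sqrt K\sqrt{|y-y'|/r_a}\le L_a|y-y'|.$$

Extend $y\mapsto\varphi_y$ from $N_a$ to $\mathbb R^d$ by Kirszbraun's theorem. Then compose with the nearest-point projection onto $\operatorname{conv}\{\varphi_y:y\in N_a\}\subset H$. We obtain an $L_a$-Lipschitz map $\psi_a:\mathbb R^d\to H$ that equals $\varphi_y$ at each $y\in N_a$. Every value $\psi_a(x)$ is a mixture with $\|\psi_a(x)\|_1\le8JK$.

Define $w_a(x)=(\psi_a(x)-\theta)_+\in H$. This map is also $L_a$-Lipschitz. On the open set $O_a=\{x:\operatorname{dist}(x,Y_a)<r_a\}$, define
$$F_a(x)=b(w_a(x)),\qquad\text{where}\quad b(w)=\frac{\int_\Sigma w(z)^2\,z}{\int_\Sigma w(z)^2}\in\mathbb R^d.$$
Below, $\|\cdot\|_{\mathrm{op}}$ and $\|\cdot\|_{\mathrm{HS}}$ are the operator and Hilbert–Schmidt norms.

**Lemma 7.** The map $F_a$ is well defined and locally Lipschitz on $O_a$, and $|F_a(x)-x|\le2$. At almost every $x\in O_a$, the following hold.

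1. $\|DF_a(x)\|_{\mathrm{op}}=O(\Lambda)$.
2. For every integer $k\ge1$ there is a subspace $W_{a,k}(x)$ of dimension at most $k+1$ that contains $F_a(x)$ and has the following property. Every orthogonal projection $\Pi$ that vanishes on it satisfies
$$\|\Pi\,DF_a(x)\|_{\mathrm{HS}}=O(J^2\Lambda/k).$$

*Proof.* Given $x\in O_a$, choose $y\in N_a$ with $|x-y|\le2r_a$. For $t\ge0$ we have $(t-\theta)_+^2\ge t^2-2\theta t$. So (4) gives
$$\|w_a(y)\|_2^2\ge K/2-16\theta JK=K/4.$$
Also $\|w_a(x)-w_a(y)\|_2\le2r_aL_a=\sqrt K/32$. Hence
$$\|w_a(x)\|_2\ge\sqrt K/4. \tag{5}$$
Since $b$ is smooth away from $0$, the map $F_a$ is well defined and locally Lipschitz.

The function $w_a(y)$ vanishes outside $B(y,3/2)$. So at most a fraction $(1/32)^2/(1/4)^2=1/64$ of the mass of $w_a(x)^2$ lies outside that ball. All of $\Sigma$ is within distance $9$ of $y$. Therefore
$$|F_a(x)-x|\le\tfrac32+\tfrac9{64}+2r_a<2.$$

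For the derivative bounds, let $x$ be a point where $w_a$ is differentiable, and put $w=w_a(x)$. Direct differentiation gives
$$Db(w)\,h=\frac2{\|w\|_2^2}\int_\Sigma w(z)h(z)\,(z-b(w)). \tag{6}$$
Since $|z-b(w)|\le10$, we have $\|Db(w)\|_{\mathrm{op}}\le20/\|w\|_2$. Multiplying by $L_a$ and using (5) and $K\ge1/4$ proves part 1.

For part 2, apply Lemma 5 to $\psi_a(x)$. Let $W_{a,k}(x)$ be the span of the resulting subspace and $b(w)$. Wherever $w(z)>0$,
$$|\Pi(z-b(w))|=|\Pi z|\le\frac{80JK}{\theta k}=O(J^2K/k).$$
By (6),
$$\|\Pi\,Db(w)\|_{\mathrm{HS}}\le\frac2{\|w\|_2^2}\Big(\int_\Sigma w(z)^2|\Pi z|^2\Big)^{1/2}=O\Big(\frac{J^2K}{k\|w\|_2}\Big).$$
Multiplying by $L_a=256\Lambda/\sqrt K$ and using (5) proves part 2. ∎

### 3.4 Gluing and the volume contradiction

Let $\rho=\eta^2/(16\Lambda)$, so that $\rho\le r_a$ for every type. On $B$, define
$$c_a(x)=\big(1-2\operatorname{dist}(x,Y_a)/\rho\big)_+,\qquad\chi_a=\frac{c_a}{\sum_{a'}c_{a'}},\qquad F=\sum_a\chi_aF_a,$$
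omitting terms with $\chi_a=0$. The denominator is at least $1$, because the sets $Y_a$ cover $B$.

Call $a$ *active* at $x$ if $\operatorname{dist}(x,Y_a)<\rho$. If $a$ is active, then $x\in O_a$. If it is not, then $\chi_a$ vanishes near $x$. So $F$ is locally Lipschitz, and hence Lipschitz, on $B$. It also satisfies
$$|F(x)-x|\le2. \tag{7}$$

At most $3J$ types are active at any point. Indeed, if $(i,K)$ is active at $x$, then Lemma 6(1) puts $U_{\lambda_i}(x)$ within $2\Lambda\rho<K/2$ of $[K,2K)$. For each $i$, this leaves at most three values of $K$.

At almost every $x\in B$,
$$DF=\sum_{a\text{ active}}\chi_a\,DF_a+\sum_{a\text{ active}}F_a\,(\nabla\chi_a)^{\mathsf T}. \tag{8}$$
Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of $DF(x)$. We have $|F_a|\le5$ and $\sum_a|\nabla\chi_a|\le2\sum_a|\nabla c_a|=O(J/\rho)$. Together with Lemma 7(1) and (1), this gives, for large $d$,
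$$\sigma_1=O(J\Lambda)\le d^2 .$$

Fix $k\ge1$. The subspaces $W_{a,k}(x)$ of the active types span a space of dimension at most $3J(k+1)\le6Jk$. Let $\Pi$ project onto its orthogonal complement. Then $\Pi$ annihilates the second sum in (8). The first sum is a convex combination, so Lemma 7(2) gives $\|\Pi DF\|_{\mathrm{HS}}=O(J^2\Lambda/k)$.

The matrix $DF-\Pi DF$ has rank at most $6Jk$. By the Eckart–Young theorem,
$$\Big(\sum_{s>6Jk}\sigma_s^2\Big)^{1/2}=O(J^2\Lambda/k).$$
For an index $s\ge12J$, take $k=\lfloor s/(12J)\rfloor\ge s/(24J)$. The sum then has at least $s/2$ terms that are at least $\sigma_s^2$. Thus
$$\sigma_s=O\big(J^3\Lambda/s^{3/2}\big).$$

Choose $c_0$ in (1) so small that this bound is at most $(d/(8s))^{3/2}$. For $s<12J$ and large $d$, we have $\sigma_s\le d^2\le d^2(d/(8s))^{3/2}$. Consequently, almost everywhere,
$$|\det DF|\le d^{24J}\Big(\frac{d^d}{8^d\,d!}\Big)^{3/2}\le d^{24J}\Big(\frac e8\Big)^{3d/2}\le4^{-d}.$$
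The last step holds for large $d$, because $(e/8)^{3/2}<1/5$ and $J=O(\log d)$. The area formula now gives
$$\operatorname{vol}F(B)\le4^{-d}\operatorname{vol}B.$$

On the other hand, let $|y|\le2$. By (7), the continuous map $x\mapsto x-F(x)+y$ sends $B$ into itself. By Brouwer's theorem it has a fixed point, at which $F(x)=y$. So $F(B)\supseteq B(0,2)$, and
$$\operatorname{vol}F(B)\ge2^{-d}\operatorname{vol}B.$$
This contradiction refutes (1) and proves Theorem 4. ∎

## 4. The upper bound

The notation in this section is independent of Section 3. We may assume $d\ge2$.

### 4.1 The random hierarchy

Let $Y\subset\mathbb R^d$ have between $2$ and $n$ points and diameter at most $D$. Put $L=\lceil\log_2n\rceil$ and $\Delta_j=2^{-j}D$.

We build a random tree of *nodes* with levels $0,\dots,L$, starting from one top node at level $0$. Each node at level $j-1<L$ has its own independent Poisson process on $\mathbb R^d\times(0,\infty)$, with intensity
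$$dz\,d\tau/\operatorname{vol}B(0,\Delta_j).$$
The points of this process are its children. A child $b=(z_b,\tau_b)$ has *time* $\tau_b$. Its *ball* is the open ball of radius $\Delta_j$ about $z_b$, and its *sphere* is the boundary of that ball.

Almost surely, the children of every such node have distinct times and dense centers, and only finitely many lie in any bounded region of $\mathbb R^d\times(0,\infty)$. We assume this from now on.

A point $y\in\mathbb R^d$ *descends* from the top node by repeatedly moving to the earliest child whose ball contains $y$. The points of $Y$ that reach the same level-$j$ node form a *level-$j$ cluster*. These partitions are nested, and level-$j$ clusters have diameter at most $2\Delta_j$.

**Proposition 8.** With probability at least $1-n^{-2}$, the following holds simultaneously for all polygonal paths with vertices in $Y$. If the path has length $\ell$ and its vertices meet $N_i$ level-$i$ clusters, then
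$$\sum_{i=1}^L\Delta_iN_i=O\big(\sqrt d\,\log n\big)\cdot(\ell+D).$$

The proof attaches a random number $Z(y,u)$ of bounded expectation to each point $y$ and direction $u$. It then bounds the cluster counts of any path by the integral of $\log Z$ along the path.

### 4.2 A potential with bounded expectation

Let $\varepsilon=1/10$, and let $\beta\ge2$ be a large absolute constant. Fix a point $y\in\mathbb R^d$ and a unit vector $u$. For a node $b$ at level $j\ge1$, define
$$M_b=\frac{d\,\big||y-z_b|-\Delta_j\big|}{\Delta_j},\qquad G_b=\sqrt d\,\frac{|\langle u,y-z_b\rangle|}{|y-z_b|},$$
with $G_b=0$ if $y=z_b$. These measure the distance from $y$ to the sphere of $b$, and the rate at which that distance changes in direction $u$. Set
$$\omega_b=e^{4G_b}\sum_{h\ge0}\exp\big(2\varepsilon(h+1)-\beta2^{h/2}M_b\big).$$

For a finite, possibly empty, set $\mathcal B$ of children of a node, let $s(\mathcal B)$ be the earliest child outside $\mathcal B$ whose ball contains $y$. Call $\mathcal B$ *admissible* if all its members are earlier than $s(\mathcal B)$.

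Put $Z_v=1$ for nodes $v$ at level $L$. For every other node, put
$$Z_v=1+e^{-\varepsilon}\sum_{\mathcal B\text{ admissible}}Z_{s(\mathcal B)}\prod_{b\in\mathcal B}\omega_bZ_b. \tag{9}$$
Let $Z(y,u)\ge1$ be the value at the top node.

**Lemma 9.** If $\beta$ is a sufficiently large absolute constant, then $\mathbb E\,Z(y,u)\le20$.

*Proof.* Let $\kappa=\int\omega_b\,dz_b/\operatorname{vol}B(0,\Delta_j)$. Write $z_b=y+\Delta_jr\xi$ with $r>0$ and $|\xi|=1$. The normalized volume measure is the product of the radial density $d\cdot r^{d-1}$ and the uniform distribution of $\xi$.

We have $M_b=d|r-1|$ and $r^{d-1}\le e^{M_b}$. The even moments of $\sqrt d\langle u,\xi\rangle$ are at most those of a standard Gaussian, so $\mathbb E_\xi e^{4G_b}\le2e^8$. Therefore
$$\kappa\le2e^8\sum_{h\ge0}e^{2\varepsilon(h+1)}\frac2{\beta2^{h/2}-1}=O(1/\beta).$$
The series converges because $e^{2\varepsilon}<\sqrt2$. Choose $\beta$ so that $\kappa\le10^{-3}$.

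Let $\zeta_j$ be the expected value of $Z_v$ at level $j$. The value $Z_b$ depends only on the processes attached to $b$ and its descendants. So the values of the children of a node are independent, identically distributed marks on that node's Poisson process.

The earliest child whose ball contains $y$ arrives at an exponential time $T$ of mean $1$. By Mecke's formula, the sets of size $k$ contribute, in expectation,
$$\zeta_j\,\mathbb E\frac{(\kappa\zeta_jT)^k}{k!}=\zeta_j(\kappa\zeta_j)^k$$
to the sum in (9) at level $j-1$. Hence $\zeta_j\le20$ implies
$$\zeta_{j-1}=1+\frac{e^{-\varepsilon}\zeta_j}{1-\kappa\zeta_j}\le1+\frac{20e^{-0.1}}{0.98}<20.$$
Since $\zeta_L=1$, the lemma follows by induction. ∎

For an ordered pair of distinct points of $Y$, average $Z(y,u)$ over the points $y$ of the segment between them, with $u$ the direction of that segment. By Markov's inequality and a union bound, with probability at least $1-n^{-2}$ all these averages are at most $20n^4$. On this event, Jensen's inequality gives
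$$\text{the average of }\ln Z\text{ on each such segment is at most }\ln(20n^4). \tag{10}$$
The rest of the proof is deterministic.

### 4.3 Proof of Proposition 8

Put $r_i=\Delta_i/(\beta\sqrt d)$. Given a path of length $\ell$, let $\ell'$ be the smallest positive multiple of $r_1$ with $\ell'\ge\ell$. Append segments between points of $Y$ until the length is at least $\ell'$. The resulting length is at most $\ell+2D$.

Let $\gamma:[0,\ell']\to\mathbb R^d$ parametrize the initial part of this path by arclength. By (10) and $Z\ge1$,
$$\int_0^{\ell'}\ln Z(\gamma(t),\gamma'(t))\,dt\le(\ell+2D)\ln(20n^4). \tag{11}$$
For each $i\in\{1,\dots,L\}$, divide $[0,\ell']$ into closed *level-$i$ intervals* of length $r_i$. These subdivisions are nested.

**Step 1: explore the nodes an interval can reach.** Let $I$ be a level-$i$ interval and put $Q=\gamma(I)$. Declare the top node *explored*. At each explored node of level less than $i$, explore the following children:

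- its *stopping child*, which is the earliest child whose ball contains all of $Q$;
- its *crossing children*, which are the children earlier than the stopping child whose spheres meet $Q$.

The stopping child exists because $\operatorname{diam}Q\le r_i<\Delta_i$. There are finitely many crossing children. Since $Q$ is connected, the ball of any other earlier child is disjoint from $Q$. So every point of $Q$ descends to level $i$ through explored nodes.

Let $C(I)$ be the set of all crossing children found in this exploration. Every explored node at a level less than $i$ has exactly one stopping child. Hence exactly $1+|C(I)|$ level-$i$ nodes are explored, and
$$N_i\le\sum_{I\text{ of level }i}(1+|C(I)|). \tag{12}$$

**Step 2: bound crossings by an integral.** From now on, evaluate $M_b$, $G_b$ and $\omega_b$ at $(\gamma(t),\gamma'(t))$. Write $j(b)$ for the level of $b$.

Let $I$ have level $i$, and let $b\in C(I)$. The function $|\gamma(t)-z_b|-\Delta_{j(b)}$ vanishes somewhere in $I$. Its derivative has absolute value $G_b/\sqrt d$ almost everywhere. Thus, throughout $I$,
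$$\frac{\Delta_{j(b)}}dM_b\le\frac1{\sqrt d}\int_IG_b,\qquad\text{that is,}\qquad\beta2^{i-j(b)}M_b\le\frac1{r_i}\int_IG_b .$$
It follows that the function
$$g_{b,i}(t)=\varepsilon+2^{-(i-j(b))/2}G_b-\beta2^{(i-j(b))/2}M_b$$
satisfies $\int_Ig_{b,i}\ge\varepsilon r_i$.

Ignore the finitely many $t$ that are interval endpoints or correspond to vertices of the path. Let $I_i=I_i(t)$ be the level-$i$ interval containing $t$. Summing gives
$$\varepsilon\sum_{i=1}^L\ \sum_{I\text{ of level }i}r_i|C(I)|\le\int_0^{\ell'}\Phi(t)\,dt,\qquad\Phi(t):=\sum_{i=1}^L\sum_{b\in C(I_i)}g_{b,i}(t). \tag{13}$$

**Step 3: bound the integrand by the potential.** We claim that
$$\Phi(t)\le\varepsilon L+\ln Z(\gamma(t),\gamma'(t)). \tag{14}$$

Fix $t$. We first establish a monotonicity property for $1\le i<L$.

*Every node of level at most $i$ that is explored for $I_{i+1}$ is explored for $I_i$. If it is crossing for $I_{i+1}$, then it is crossing for $I_i$.*

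Argue downward from the top node, and consider a parent explored for both intervals. Its stopping child for the larger interval is no earlier than its stopping child for the smaller one. So crossing children for the smaller interval remain crossing for the larger one. The stopping child for the smaller interval either remains the stopping child, or is earlier than the new stopping child. In the latter case its ball contains part, but not all, of the connected set $\gamma(I_i)$, so it becomes a crossing child. This proves the property.

Let $\mathcal M=\bigcup_iC(I_i)$. By monotonicity, each $b\in\mathcal M$ belongs to $C(I_i)$ exactly for $i=j(b),\dots,j(b)+h_b$, for some $h_b\ge0$. Since $\sum_{h\ge0}2^{-h/2}<4$,
$$\Phi(t)\le\sum_{b\in\mathcal M}\Big(\varepsilon(h_b+1)+4G_b-\beta2^{h_b/2}M_b\Big)\le\sum_{b\in\mathcal M}\big(\ln\omega_b-\varepsilon(h_b+1)\big). \tag{15}$$

Let $\mathcal T$ consist of the top node and, for each $i$, the level-$i$ nodes explored for $I_i$. By monotonicity, $\mathcal T$ is a subtree. The number of its nodes other than the top node is
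$$m=\sum_{i=1}^L(1+|C(I_i)|)=L+\sum_{b\in\mathcal M}(h_b+1).$$
So $\mathcal T$ has at most $m$ internal nodes.

Consider an internal node of $\mathcal T$ at level $i-1$. Its children in $\mathcal T$ are its set $\mathcal B$ of crossing children for $I_i$, together with its stopping child for $I_i$. For $y=\gamma(t)$, that stopping child is exactly $s(\mathcal B)$, and $\mathcal B$ is admissible. As the internal node varies, the sets $\mathcal B$ are disjoint and have union $\mathcal M$.

Keep only this one term of (9) at each internal node of $\mathcal T$, and use $Z_v\ge1$ at its leaves. We obtain
$$Z(\gamma(t),\gamma'(t))\ge e^{-\varepsilon m}\prod_{b\in\mathcal M}\omega_b .$$
Together with (15), this proves (14).

**Step 4: sum up.** By (11)–(14),
$$\sum_{i=1}^Lr_iN_i\le2L\ell'+\varepsilon^{-1}(\ell+2D)\ln(20n^4)=O(\log n)\cdot(\ell+D).$$
Multiplying by $\beta\sqrt d$ proves Proposition 8. ∎

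### 4.4 Proof of Theorem 2

By Lemma 3, it suffices to bound the Steiner ratio. By the Johnson–Lindenstrauss lemma, it suffices to prove the bound $O(\sqrt d\log n)$ in $\mathbb R^d$.

Translate so that $o=0$, and put
$$X_k=\{x\in X:2^k\le|x|<2^{k+1}\},\qquad D_k=2^{k+2}\qquad(k\in\mathbb Z).$$
Build the hierarchy of Section 4.1, with $D=D_k$, for each $X_k$ that has at least two points. With probability at least $1-1/n$, all these hierarchies satisfy Proposition 8.

**The tree.** Fix an ordering of $X$, and call the first point of a cluster its *hub*. Regard singletons as clusters of level $L+1$. Join the hub of each cluster to the hub of its parent cluster whenever the two differ. Join the first point of each nonempty $X_k$ to $o$. Every other point of $X_k$ receives exactly one edge to an earlier point, so the result is a spanning tree.

**The cost in one annulus.** Fix $S\subseteq X\setminus\{o\}$. If $S_k=S\cap X_k$ is nonempty, let $\ell_k$ be the length of a shortest polygonal path with vertex set $S_k$. The routes from $S_k$ use:

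- at most $N_i$ edges from level $i$ to level $i-1$, each of length at most $4\Delta_i$, for $1\le i\le L$;
- at most $n$ edges from level $L+1$, each of length at most $2\Delta_L\le2D_k/n$;
- one edge to $o$, of length at most $D_k$.

By Proposition 8, their total length is $O(\sqrt d\log n)(\ell_k+D_k)$. This bound is immediate when $|X_k|=1$.

**Summing over annuli.** It remains to show that
$$\sum_{k:\,S_k\ne\emptyset}(\ell_k+D_k)=O(\mathrm{OPT}(S)).$$
The terms $D_k$ sum to at most $8\max_{x\in S}|x|\le8\,\mathrm{OPT}(S)$.

For the terms $\ell_k$, take a curve $\Gamma$ through $S$ of length at most $2\,\mathrm{OPT}(S)$. Let $g:[0,\infty)\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[1,2]$, and zero outside $[1/2,4]$. The map $\pi_k(x)=g(|x|/2^k)\,x$ is $9$-Lipschitz and fixes $S_k$. It vanishes outside the annulus $2^{k-1}\le|x|\le2^{k+2}$.

The curve $\pi_k\circ\Gamma$ visits all of $S_k$. So $\ell_k$ is at most $9$ times the arclength that $\Gamma$ spends in this annulus. Each point lies in at most four of these annuli. Hence $\sum_k\ell_k\le72\,\mathrm{OPT}(S)$, which completes the proof. ∎

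**Constructing the tree.** The tree can be sampled in expected polynomial time, given real arithmetic and uniform sampling from a ball. Only balls that capture an unassigned point of the current cluster matter. The next such center is uniform in the union of the radius-$\Delta_j$ balls about the unassigned points. To sample it, choose one of those balls uniformly, choose a uniform point in it, and accept with probability one over the number of those balls that contain it. This takes at most $n$ trials in expectation.

## 5. Remarks

Traversing the tree of Theorem 2 in depth-first order gives an $O(\log^{3/2}n)$-competitive universal traveling salesman tour for every Euclidean metric. Our lower bound does not extend to universal tours.

By Theorem 2, a lower bound with exponent larger than $3/2$ would require non-Euclidean metrics. Whether such metrics exist remains open.
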